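\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{quest}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\pc}{\preccurlyeq}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Second moments beyond the large sieve]{Farey fractions and second moments\\ beyond the large sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Lindel\"of hypothesis on average for the second moment of $L(\frac12+it,f\otimes\chi)$ over primitive characters of conductor at most $Q$, where $t$ and the spectral parameter of the Maa{\ss} form or Eisenstein series $f$ may be as large as $Q^{1+\delta}$. This passes the limit of the large sieve by a power. The main tool is a sharp mean value inequality on products of two Farey sets.
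\end{abstract}

\maketitle

\section{Introduction}

\subsection{Moments and their spectral expansions}
Several of the strongest estimates for moments of degree four come from turning the moment into a sum over the automorphic spectrum, as in Motohashi's formula \cite{Mo}. The first examples are due to Iwaniec \cite{Iw1} and Good \cite{Go}, who treat the fourth moment of $\zeta$ and the second moment of a modular $L$-function on intervals $[T,T+T^{2/3}]$. Petrow and Young \cite{PY} found the analogue for cosets of Dirichlet characters. Blomer, Jana and Nelson \cite{BJN} have given an exact expansion of the second moment for Maa{\ss} forms, with explicit transforms at every place. The range of such bounds ends where the spectral side, estimated with absolute values, overtakes the main term.

In this paper we pass that point for a classical family. Let $f$ be a Hecke--Maa{\ss} cusp form or a unitary Eisenstein series for $\SL_2(\Z)$ with spectral parameter $r\in\R$. For $t\in\R$ put
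\begin{equation*}
\mathcal{M}_f(Q,t):=\sum_{q\leq Q}\ \sumstar_{\chi \bmod q}|L(\tfrac12+it,f\otimes\chi)|^2,\qquad T:=1+|t|+|r|,
\end{equation*}
where the star restricts to primitive characters. There is no average over $t$ or $f$. The approximate functional equation has up to $QT$ terms, so the large sieve gives
\begin{equation}\label{classical}
\mathcal{M}_f(Q,t)\ll (QT)^{\eps}(Q^2+QT).
\end{equation}
The spectral expansion leads to the same threshold. On a rough count, for fixed $f$ and a test function of unit width at height $T$, the dual side of \cite[Theorem 4]{BJN} or of \cite{BHKM}, summed over $q$, consists of $T^2$ oscillating terms of size $Q/T$.

When $T$ is small compared with the modulus, much more is known; see \cite{Yo,KMS,Wu}. The asymptotic large sieve \cite{CIS} refines the large sieve for sums of length up to about $Q^2$. We know of no bound of Lindel\"of strength for $\mathcal{M}_f(Q,t)$ when $Q$ is smaller than $T$ by a power, except where the conductor drops. This suggests two questions.

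\begin{quest}\label{Q1}
Can an inequality of large sieve type stay sharp, for arbitrary coefficients, when the sample points are too sparse to resolve the oscillation?
\end{quest}

\begin{quest}\label{Q2}
Does $\mathcal{M}_f(Q,t)\ll Q^{2+\eps}$ hold for $Q=T^{1-\delta}$ with some fixed $\delta>0$?
\end{quest}

We answer both in the affirmative, and the first answer is the tool for the second.

\subsection{A large sieve for pairs of fractions}
For $s_1,s_2\in\R$ and a function $g$ on a compact interval $K$, let
\begin{equation*}
\T g(x,y):=\int_K g(u)\,|u-x|^{is_1}|u-y|^{is_2}\,du .
\end{equation*}
If $g$ is the boundary distribution of $f$, this is essentially a piece of the period of $f$ along the geodesic from $x$ to $y$.

\begin{theorem}\label{thm1}
There is an absolute constant $\eta>0$ with the following property. Let $I,J,K$ be pairwise disjoint compact intervals, let $T\geq1$ and $z\in\R$, and suppose that
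\begin{equation*}
T^{1-\eta}\leq|s_1|\leq|s_2|=T,\qquad T^{1-\eta}\leq Q_1,Q_2\leq T^{1+\eta},\qquad T^{-\eta}\leq D\leq1 .
\end{equation*}
Let $\mathcal{F}_i$ be the set of $x$ such that $z+Dx$ is rational with denominator at most $(Q_i/D)^{1/2}$. Then for every $g\in L^2(K)$,
\begin{equation}\label{main-sieve}
\sum_{x\in\mathcal{F}_1\cap I}\ \sum_{y\in\mathcal{F}_2\cap J}|\T g(x,y)|^2\ll_{I,J,K}\frac{Q_1Q_2}{T}\|g\|_2^2 .
\end{equation}
\end{theorem}

The basic case is $z=0$, $D=1$. The set $\mathcal{F}_i$ is $Q_i^{-1}$-spaced, and the right-hand side of \eqref{main-sieve} is what one gets on replacing both sums by integrals. The ordinary large sieve gives the constant $Q_1(1+Q_2/T)$, which loses a factor $T/Q_2$ once $Q_2<T$.

The function $\T g$ oscillates at scale about $1/T$ in each variable, but it has only about $T$ degrees of freedom. On a small square, the part coming from a short interval in $u$ is a function of a single linear form in $x$ and $y$. Two applications of Cauchy--Schwarz then remove $g$ and leave a four-point correlation of each Farey set. The two sets look locally like the slopes of two independent random lattices, and the invariance of Haar measure makes all non-degenerate correlations negligible.

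\begin{remark}
The ingredients have their own history. The double Cauchy--Schwarz inequality is the one used by Gowers \cite{Gow} for four-term progressions; see \cite{CLTT,Ch} for its role in oscillatory integrals. It was suggested here by the Darmois--Skitovich principle that a generic linear substitution destroys product structure. Mean value theorems have been beaten in large value problems by Guth--Maynard \cite{GM} and de Faveri--Pandey \cite{dFP}. Lemma \ref{bilinear} is H\"ormander's argument \cite{Ho}. For Farey statistics in terms of lattices, see \cite{Ma,AC}.
\end{remark}

\subsection{Moments of $L$-functions}
A modular substitution turns the fractions $a/q$ with $q\leq Q$ into a product of two Farey sets. Together with Theorem \ref{thm1}, this gives our main result.

\begin{theorem}\label{thm2}
There is an absolute constant $\delta>0$ such that
\begin{equation*}
\mathcal{M}_f(Q,t)\ll_\eps (QT)^{\eps}\big(Q^2+T^{2-2\delta}\big),
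\end{equation*}
uniformly in $f$, $t$ and $Q\geq1$.
\end{theorem}

The theorem covers a fixed Maa{\ss} form at a large height, and also central values for forms of large eigenvalue. For the Eisenstein series with $r=0$ it says that
\begin{equation*}
\sum_{q\leq Q}\ \sumstar_{\chi\bmod q}|L(\tfrac12+it,\chi)|^4\ll Q^{2+\eps}\qquad\text{for every } |t|\leq Q^{1+\delta}.
\end{equation*}

\begin{remark}
The constant $\delta$ is effective but small, and we have not computed it. The average over $q$ is essential, because it creates the product structure. In particular, we do not improve the exponent $2/3$ of Iwaniec and Good for a single modulus, and Theorem \ref{thm2} gives no new bound for an individual $L$-value.
\end{remark}

\subsection{An application}
Near the critical line, zero detection cannot afford to lose a power in the moment. For $Q=T^{1-\delta}$ the bound \eqref{classical} is therefore of no use there, while Theorem \ref{thm2} gives a saving in every half-plane $\Re s\geq\sigma>1/2$.

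\begin{theorem}\label{thm3}
Let $Q\geq T^{1-\delta}$ and $1/2<\sigma<1$. The number of primitive characters $\chi$ of conductor at most $Q$ for which $L(s,f\otimes\chi)$ has a zero with $\Re s\geq\sigma$ and $|\Im s-t|\leq1$ is
\begin{equation*}
\ll_{\sigma,\eps} Q^{\frac{8(1-\sigma)}{3-2\sigma}+\eps}.
\end{equation*}
\end{theorem}

\section{Local results}

No $L$-functions occur in this section. We collect three analytic inequalities in \S\ref{sec22}, study the slopes of a random lattice in \S\ref{sec23}, and prove Theorem \ref{thm1} in \S\ref{sec24}.

\subsection{Notation}
We keep the hypotheses of Theorem \ref{thm1}, and may take $T$ large. Write $e(x)=e^{2\pi ix}$. Let $\kappa>0$ be a small absolute constant, let $\eta$ be small in terms of $\kappa$, and put
\begin{equation*}
L:=T^{\kappa},\qquad R:=L^{3/2},\qquad \Delta:=T^{-2\eta}L^{-1}.
\end{equation*}
We write $A\pc B$ if $A\ll T^{O(\eta)}B$, where the constant in the exponent is absolute and does not depend on $\kappa$. We write $A\approx1$ if $1\pc|A|\pc1$. A quantity is negligible if it is $O_k(T^{-k})$ for all $k$.

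Fix compact intervals $I',J'$ containing $I,J$ in their interiors, with $I',J',K$ still pairwise disjoint. Fix a non-negative $\phi\in C_c^\infty(-1,1)$ of integral $1$, and an even smooth function $w$ with $\mathbf{1}_{[-1,1]}\leq w\leq\mathbf{1}_{[-2,2]}$.

We use integration by parts in the following form. Suppose that $A$ has bounded support and bounded derivatives. Suppose that on this support the real phase $\Phi$ satisfies $|\nabla\Phi|\geq\theta M$, with $0<\theta\leq1$, and that its derivatives of positive order are $O(M)$. Then
\begin{equation}\label{parts}
\int A e^{i\Phi}\ll_k(1+\theta^2M)^{-k}.
\end{equation}

\subsection{Three inequalities}\label{sec22}
The first is the ordinary large sieve.

\begin{lemma}\label{sieve}
Let $g$ be supported in an interval $P\subseteq K$ of small length $\ell$, and let $\mathcal{Y}$ be a $Q^{-1}$-spaced subset of a small fixed neighbourhood of $J'$. Then for $x\notin K$,
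\begin{equation*}
\sum_{y\in\mathcal{Y}}|\T g(x,y)|^2\ll(\ell+Q/T)\|g\|_2^2 .
\end{equation*}
\end{lemma}

\begin{proof}
Absorb $|u-x|^{is_1}$ into $g$, and let $A$ be a smooth majorant of $\mathbf{1}_P$ at scale $\ell$. By \eqref{parts},
\begin{equation*}
\int A(u)\Big|\frac{u-y}{u-y'}\Big|^{is_2}du\ll\ell(1+\ell T|y-y'|)^{-2}.
\end{equation*}
The sum of this over $y'\in\mathcal{Y}$ is $O(\ell+Q/T)$. Now use duality and Schur's test.
\end{proof}

For $x\in I'$, $y\in J'$ and $u,u'\in K$, let
\begin{equation*}
\mathsf{M}(x,y;u,u'):=\begin{pmatrix}(x-u)^{-2}&(x-u')^{-2}\\(y-u)^{-2}&(y-u')^{-2}\end{pmatrix}.
\end{equation*}
The numbers $(x-u)(y-u')$ and $(x-u')(y-u)$ have the same sign and differ by $(x-y)(u-u')$. Hence
\begin{equation}\label{det}
|\det\mathsf{M}(x,y;u,u')|\asymp|u-u'| .
\end{equation}
We call two intervals $U,U'\subseteq K$ a \emph{separated pair} if they have length at most $\Delta$ and distance $\gg T^{-\eta}$. Their left endpoints are denoted by $u_0,u_0'$.

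\begin{lemma}\label{bilinear}
If $g$ and $g'$ are supported in the two intervals of a separated pair, then
\begin{equation*}
\int_{I'}\int_{J'}|\T g(x,y)\,\T g'(x,y)|^2\,dy\,dx\pc T^{-2}\|g\|_2^2\|g'\|_2^2 .
\end{equation*}
\end{lemma}

\begin{proof}
Insert a smooth majorant in $(x,y)$ and open the square, with variables $u_1,u_2\in U$ and $u_1',u_2'\in U'$. Put $\mathbf{h}=(u_1-u_2,\,u_1'-u_2')^{\top}$. The gradient of the phase in $(x,y)$ is
\begin{equation*}
\operatorname{diag}(s_1,s_2)\big(\mathsf{M}(x,y;u_0,u_0')+O(\Delta)\big)\mathbf{h}.
\end{equation*}
By \eqref{det} its length is $\gg T^{1-2\eta}|\mathbf{h}|$, while all derivatives of the phase are $O(T|\mathbf{h}|)$. By \eqref{parts}, the $(x,y)$-integral is $\pc(1+T|\mathbf{h}|)^{-3}$. Schur's test finishes the proof.
\end{proof}

For $F\in C_c(\R)$, put
\begin{equation*}
\Box F(h,k):=\int_\R F(p)\overline{F(p+h)F(p+k)}F(p+h+k)\,dp .
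\end{equation*}

\begin{lemma}\label{box}
Let $F_1,F_2\in C_c(\R)$ and $G,G'\in L^2(\R)$, and let $\alpha,\alpha',\beta,\beta'$ be real numbers with $\mathfrak{d}:=\alpha\beta'-\alpha'\beta\neq0$. Then
\begin{equation*}
\Big|\iint F_1(p)F_2(p')G(\alpha p+\beta p')\overline{G'(\alpha'p+\beta'p')}\,dp\,dp'\Big|^4\leq\frac{\mathcal{U}}{|\mathfrak{d}|}\|G\|_2^4\|G'\|_2^4,
\end{equation*}
where
\begin{equation}\label{defU}
\mathcal{U}:=\iint\Box F_1(\beta'h,-\beta k)\,\Box F_2(-\alpha'h,\alpha k)\,dh\,dk\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
Take $\zeta=\alpha p+\beta p'$ and $\zeta'=\alpha'p+\beta'p'$ as variables, and let $\mathcal{K}$ be the operator with kernel $\mathcal{K}(\zeta,\zeta')=F_1(p)F_2(p')$. The integral is at most $|\mathfrak{d}|^{-1}\|\mathcal{K}\|\|G\|_2\|G'\|_2$ in absolute value. The translation of $(\zeta,\zeta')$ by $(\mathfrak{d}h,\mathfrak{d}k)$ moves $(p,p')$ by $(\beta'h-\beta k,\,-\alpha'h+\alpha k)$. Therefore $\|\mathcal{K}\|^4\leq\operatorname{tr}\big((\mathcal{K}\mathcal{K}^*)^2\big)=|\mathfrak{d}|^3\,\mathcal{U}$.
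\end{proof}

\subsection{Slopes in a random lattice}\label{sec23}
Let $\mathcal{L}=\SL_2(\R)/\SL_2(\Z)$ be the space of unimodular lattices in $\R^2$, with invariant probability measure $d\Lambda$. A sum over $v\in\Lambda$ will run over the primitive vectors $v=(v_1,v_2)$ with $v_2\neq0$, taken up to sign. The slope of $v$ is $p_v:=v_1/v_2$. Distinct such vectors have determinant at least $1$ in absolute value, so
\begin{equation}\label{spacing}
|p_v-p_{v'}|\geq 1/16\qquad\text{if } |v_2|,|v_2'|\leq4 .
\end{equation}
This holds uniformly in $\Lambda$, so the cusp of $\mathcal{L}$ causes no difficulty.

Let $\xi\approx1$, and let $\psi$ be supported in $[-1,1]$ with $\psi^{(j)}\ll_j1$. Define
\begin{equation}\label{defF}
F_\Lambda(p)=F_{\Lambda,\xi,\psi}(p):=\frac1L\sum_{v\in\Lambda}w(v_2)\,\psi\Big(\frac{p_v}{R}\Big)\phi\Big(\frac{p-p_v}{L}\Big)e(\xi p_v).
\end{equation}
This function is supported in $[-2R,2R]$.

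\begin{prop}\label{fourpoint}
For all $h,k\in\R$ we have
\begin{equation*}
\int_{\mathcal{L}}\Box F_\Lambda(h,k)\,d\Lambda\pc RL^{-2}.
\end{equation*}
The integral is negligible if $\min(|h|,|k|)\geq10L$.
\end{prop}

\begin{proof}
We use three families of elements of $\SL_2(\R)$. The maps
\begin{equation*}
v\mapsto(v_1+pv_2,\,v_2),\qquad v\mapsto(v_1,\,v_2+\sigma v_1),\qquad v\mapsto(\rho^{1/2}v_1,\,\rho^{-1/2}v_2)
\end{equation*}
change a slope $p_v$ into $p_v+p$, $p_v/(1+\sigma p_v)$ and $\rho p_v$ respectively. Given four slopes $p_1,\dots,p_4$, write
\begin{equation*}
q_i:=\frac{p_i}{1+\sigma p_i},\qquad \Theta(\sigma):=q_1-q_2-q_3+q_4 .
\end{equation*}
Since $\partial_\sigma q_i=-q_i^2$, we have
\begin{equation}\label{Theta}
\Theta^{(j)}(\sigma)=(-1)^jj!\,\big(q_1^{j+1}-q_2^{j+1}-q_3^{j+1}+q_4^{j+1}\big).
\end{equation}

(1) By H\"older's inequality, the first claim follows from
\begin{equation}\label{L4}
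\int_{\mathcal{L}}|F_\Lambda(p)|^4\,d\Lambda\pc L^{-2}\qquad(p\in\R).
\end{equation}
After a translation of the slopes, the left-hand side is $L^{-4}$ times the mean of
\begin{equation*}
\Big|\sum_{v\in\Lambda}w(v_2)\tilde\phi(p_v/L)e(\xi p_v)\Big|^4,
\end{equation*}
where $\tilde\phi$ is supported in $[-1,1]$ and has bounded derivatives. Replace $\Lambda$ by its image under the second and then the third map, and average smoothly over $|\sigma|\leq1/(10L)$ and $1\leq\rho\leq2$. This does not change the mean.

Now fix $\Lambda$. A vector that contributes for some $(\rho,\sigma)$ has $|p_v|\leq2L$ and $|v_2|\leq4$, so \eqref{spacing} applies. Opening the fourth power gives, for each quadruple, an integral in $(\rho,L\sigma)$ with phase $2\pi\xi\rho\,\Theta(\sigma)$ and an amplitude with bounded derivatives. Put
\begin{equation*}
\mathcal{N}(\sigma):=|\Theta(\sigma)|+|\Theta'(\sigma)|/L .
\end{equation*}
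A power sum in two variables is a weighted homogeneous polynomial in the first two power sums. So \eqref{Theta} and $q_i\ll L$ give $\Theta^{(j)}(\sigma)\ll_jL^j\mathcal{N}(\sigma)$. The case $j=2$ and Gronwall's inequality show that $\mathcal{N}(\sigma)\asymp\mathcal{N}(0)$. By \eqref{parts}, the integral is $\ll(1+|\xi|\mathcal{N}(0))^{-3}$.

Let $M\geq1$. We have $\Theta'(0)=-2(p_1-p_2)(p_1-p_3)+O(L|\Theta(0)|)$, so the condition $\mathcal{N}(0)\leq M$ implies
\begin{equation*}
|p_1-p_2-p_3+p_4|\leq M,\qquad (p_1-p_2)(p_1-p_3)\ll LM .
\end{equation*}
By \eqref{spacing} there are $O(L)$ choices of $p_1$, then $O(LM\log L)$ choices of $(p_2,p_3)$, and then $O(M)$ choices of $p_4$. Summing dyadically over $M$, we obtain a total of $\ll(1+|\xi|^{-2})L^2\log L\pc L^2$. This proves \eqref{L4}.

(2) Let $\min(|h|,|k|)\geq10L$ and $m:=\max(|h|,|k|)$. We may assume $m\leq4R$. It suffices to show that for each $p$ the mean of
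\begin{equation*}
F_\Lambda(p)\overline{F_\Lambda(p+h)F_\Lambda(p+k)}F_\Lambda(p+h+k)
\end{equation*}
is negligible. Translate the slopes so that $p$ moves to the origin. Then apply the second map, and average smoothly over $|\sigma|\leq\sigma_0:=L/(100m^2)$.

For fixed $\Lambda$ we get a sum of $O(L^4)$ integrals in $\sigma/\sigma_0$, each with phase $2\pi\xi\Theta(\sigma)$. On the support of the amplitude, $q_1,q_2,q_3,q_4$ lie within $L$ of $0,h,k,h+k$. For $j\geq1$ we have
\begin{equation}\label{qder}
\sigma_0^j\partial_\sigma^jq_i\ll_j m(L/m)^j\leq L,
\end{equation}
so the amplitude has bounded derivatives. By \eqref{Theta},
\begin{equation*}
|\Theta'(\sigma)+2hk|\leq8Lm+4L^2\leq|hk| .
\end{equation*}
Thus the first derivative of the phase has size $M:=|\xi|\sigma_0|hk|\gg|\xi|L^2/m$. By \eqref{qder}, the higher derivatives are $\ll|\xi|L^2/m\ll M$. Since $M\gg|\xi|L^{1/2}\gg L^{1/4}$, the claim follows from \eqref{parts}.
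\end{proof}

Farey fractions are slopes of lattices on a closed horocycle. For $x\in\R$ and $C\geq1$, let
\begin{equation*}
\Lambda(x,C):=\big\{\big(C(d-cx),\,c/C\big):(c,d)\in\Z^2\big\}.
\end{equation*}
The reduced fraction $d/c$ corresponds to a vector with $v_2=c/C$ and slope $C^2(d/c-x)$.

\begin{lemma}\label{equi}
There are absolute constants $c_0,d_0>0$ with the following property. Let $\Phi$ be a smooth function on $I'\times\mathcal{L}$ whose derivatives of order at most $d_0$, in $x$ and along a fixed basis of $\mathfrak{sl}_2(\R)$, are bounded by $B$. Then
\begin{equation*}
\int_{I'}\Phi\big(x,\Lambda(z+Dx,C)\big)\,dx=\int_{I'}\int_{\mathcal{L}}\Phi(x,\Lambda)\,d\Lambda\,dx+O(BD^{-1}C^{-c_0}).
\end{equation*}
The same holds with $J'$ in place of $I'$.
\end{lemma}

\begin{proof}
For $\Phi$ independent of $x$ and any interval $E$ of length at most $1$, the effective equidistribution of expanding horocycles (\cite[\S2.4]{KM}; see also \cite{St}) states that
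\begin{equation*}
\int_E\Phi(\Lambda(x,C))\,dx=|E|\int_{\mathcal{L}}\Phi\,d\Lambda+O(BC^{-2c_0}).
\end{equation*}
In general, cut $I'$ into intervals of length about $C^{-c_0}$ and freeze the first variable on each.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}\label{sec24}

\emph{Step 1: reduction to separated pairs.} Put $C_i=(Q_i/D)^{1/2}$. If $z+Dx$ is rational with denominator $c$, let $w_i(x)=w(c/C_i)$; otherwise let $w_i(x)=0$. For a function $\Psi(x,y)$, define
\begin{equation*}
\langle\Psi\rangle:=\int_{I'}\int_{J'}\sum_{x,y}w_1(x)w_2(y)\,\phi\Big(\frac{p_x}{R}\Big)\phi\Big(\frac{p_y}{R}\Big)\Psi(x,y)\,dy_0\,dx_0,
\end{equation*}
where $p_x=Q_1(x-x_0)$ and $p_y=Q_2(y-y_0)$. The left-hand side of \eqref{main-sieve} is at most $Q_1Q_2R^{-2}\langle|\T g|^2\rangle$.

Cut $K$ into intervals $P$ of length $\asymp T^{-\eta}$, write $g_P=g\mathbf{1}_P$, and expand the square. The support of $w_i$ is $(4Q_i)^{-1}$-spaced. By Lemma \ref{sieve}, the pairs of equal or adjacent intervals contribute
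\begin{equation*}
\ll\sum_PQ_1\Big(T^{-\eta}+\frac{Q_2}{T}\Big)\|g_P\|_2^2\ll\frac{Q_1Q_2}{T}\|g\|_2^2 .
\end{equation*}
For the other pairs, cut each $P$ into intervals $U$ of length between $\Delta/2$ and $\Delta$. We shall show that every separated pair satisfies
\begin{equation}\label{claim}
\big\langle\T g_U\,\overline{\T g_{U'}}\big\rangle\pc R^{7/4}L^{-3/4}T^{-1}\|g_U\|_2\|g_{U'}\|_2 .
\end{equation}
Since $(\sum_U\|g_U\|_2)^2\pc L\|g\|_2^2$, the other pairs then contribute
\begin{equation*}
\pc\frac{Q_1Q_2}{T}\Big(\frac LR\Big)^{1/4}\|g\|_2^2=\frac{Q_1Q_2}{T}\,T^{-\kappa/8}\|g\|_2^2,
\end{equation*}
which is acceptable when $\eta$ is small in terms of $\kappa$.

\emph{Step 2: linearization.} Fix $x_0\in I'$ and $y_0\in J'$, and put
\begin{equation*}
\xi_1=\frac{s_1}{2\pi Q_1}\Big(\frac1{x_0-u_0}-\frac1{x_0-u_0'}\Big),\quad \alpha=\frac{s_1}{2\pi Q_1(x_0-u_0)^2},\quad \alpha'=\frac{s_1}{2\pi Q_1(x_0-u_0')^2}.
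\end{equation*}
Define $\xi_2,\beta,\beta'$ in the same way from $s_2,Q_2,y_0$. These six numbers are $\approx1$ and $O(T^{\eta})$. By \eqref{det}, we also have $\alpha\beta'-\alpha'\beta\approx1$. For $u\in U$ and $u'\in U'$, let
\begin{equation*}
\omega_1=\alpha(u-u_0)-\alpha'(u'-u_0'),\qquad \omega_2=\beta(u-u_0)-\beta'(u'-u_0').
\end{equation*}
Taylor's formula gives
\begin{equation*}
\Big|\frac{u-x}{u'-x}\Big|^{is_1}\Big|\frac{u-y}{u'-y}\Big|^{is_2}=\Big|\frac{u-x_0}{u'-x_0}\Big|^{is_1}\Big|\frac{u-y_0}{u'-y_0}\Big|^{is_2}e\big((\xi_1+\omega_1)p_x+(\xi_2+\omega_2)p_y+\mathcal{E}\big).
\end{equation*}
Here $\mathcal{E}$ is holomorphic in the four variables
\begin{equation}\label{vars}
\frac{p_x}{2R},\qquad\frac{p_y}{2R},\qquad\frac{u-u_0}{2\Delta},\qquad\frac{u'-u_0'}{2\Delta}
\end{equation}
on the polydisc of radius $2$, where $\mathcal{E}\pc R^2/T+R\Delta^2$. In particular $\mathcal{E}$ is bounded there.

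Let $\check\phi(\omega)=\int\phi(\tau)e(\omega\tau)\,d\tau$. On the same polydisc $L\omega_i\ll T^{-\eta}$, so the function $e(\mathcal{E})/(\check\phi(L\omega_1)\check\phi(L\omega_2))$ is holomorphic and bounded. Expand it as a power series in the variables \eqref{vars}. The coefficient of multi-index $(j_1,j_2,j,j')$ is $O(2^{-j_1-j_2-j-j'})$, uniformly in $x_0$ and $y_0$. So it suffices to treat one monomial, with absolute values inside the $(x_0,y_0)$-integral and with uniform constants.

We insert the identity
\begin{equation*}
\check\phi(L\omega_1)e(\omega_1p_x)=\frac1L\int\phi\Big(\frac{p-p_x}{L}\Big)e(\omega_1p)\,dp
\end{equation*}
and its analogue for $p_y$. The contribution of one monomial to the sum over $x$ and $y$ becomes
\begin{equation*}
\mathcal{B}=\iint F_1(p)F_2(p')\,G(\alpha p+\beta p')\overline{G'(\alpha'p+\beta'p')}\,dp\,dp'.
\end{equation*}
Here $F_i=F_{\Lambda_i,\xi_i,\psi_i}$ is as in \eqref{defF}, with
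\begin{equation*}
\Lambda_1=\Lambda(z+Dx_0,C_1),\qquad\Lambda_2=\Lambda(z+Dy_0,C_2),\qquad\psi_i(\tau)=(\tau/2)^{j_i}\phi(\tau).
\end{equation*}
The derivatives of $\psi_i$ are bounded uniformly in $j_i$. Moreover,
\begin{equation*}
G(\zeta)=\T g_{\zeta}(x_0,y_0),\qquad g_\zeta(u)=g_U(u)\Big(\frac{u-u_0}{2\Delta}\Big)^{j}e(\zeta(u-u_0)),
\end{equation*}
and $G'$ is defined likewise from $U'$ and $j'$. Note that $|g_\zeta|\leq|g_U|$ and that $g_\zeta$ does not depend on $(x_0,y_0)$.

\emph{Step 3: removing $g$.} By the support of the $F_i$, we may restrict $G$ and $G'$ to a fixed interval of length $\pc R$. Lemma \ref{bilinear}, applied for each pair of arguments, gives
\begin{equation*}
\int_{I'}\int_{J'}\|G\|_2^2\|G'\|_2^2\,dy_0\,dx_0\pc R^2T^{-2}\|g_U\|_2^2\|g_{U'}\|_2^2 .
\end{equation*}
By Lemma \ref{box} and H\"older's inequality,
\begin{equation}\label{afterCS}
\int_{I'}\int_{J'}|\mathcal{B}|\,dy_0\,dx_0\pc\frac RT\|g_U\|_2\|g_{U'}\|_2\Big(\int_{I'}\int_{J'}\mathcal{U}\,dy_0\,dx_0\Big)^{1/4}.
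\end{equation}

\emph{Step 4: the four-point correlations.} Regard \eqref{defU} as a function of four free variables $x_0,y_0,\Lambda_1,\Lambda_2$, the first two entering through $\xi_1,\xi_2,\alpha,\alpha',\beta,\beta'$. In the coordinates $(p,v_2)$, where $p$ is the slope, the Lie algebra acts through the vector fields
\begin{equation*}
\partial_p,\qquad 2p\,\partial_p-v_2\partial_{v_2},\qquad -p^2\partial_p+pv_2\partial_{v_2}.
\end{equation*}
By \eqref{spacing}, the sum \eqref{defF} has $O(R)$ terms. Hence the derivatives of $\mathcal{U}$ of order at most $d_0$ are $O(L^{A_0})$ for an absolute constant $A_0$.

Apply Lemma \ref{equi} first in $x_0$ and then in $y_0$. Since $C_i\geq T^{1/3}$, the error is $O(1)$ once $\kappa$ is small enough. In the main term $\Lambda_1$ and $\Lambda_2$ are independent, so each of the two factors in \eqref{defU} is replaced by its mean over $\mathcal{L}$. By Proposition \ref{fourpoint}, the product of these means is $\pc R^2L^{-4}$. It vanishes unless $h,k\pc R$, and it is negligible unless $\min(|h|,|k|)\pc L$. Therefore
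\begin{equation*}
\int_{I'}\int_{J'}\mathcal{U}\,dy_0\,dx_0\pc RL\cdot R^2L^{-4}+1\ll R^3L^{-3}.
\end{equation*}
Together with \eqref{afterCS}, this gives \eqref{claim} and completes the proof.\qed

\section{Global results}

In this section we prove Theorem \ref{thm2} with $\delta=\eta/20$. In \S\ref{sec31} we state a mean value estimate for additive twists. It is proved in \S\ref{sec32} and \S\ref{sec33}, and applied in \S\ref{sec34}. The value of $\eps$ may change from line to line.

\subsection{Notation and additive twists}\label{sec31}
Let $\lambda(n)$ be the Hecke eigenvalues of $f$, extended to negative $n$ according to its parity. In the Eisenstein case, $\lambda(n)=\sum_{ab=|n|}(a/b)^{ir}$. They are real, and they satisfy $\lambda(n)\ll|n|^{1/4+\eps}$ and, by \cite{Iw2} in the cuspidal case,
\begin{equation}\label{RS}
\sum_{n\leq X}\lambda(n)^2\ll X\big((1+|r|)X\big)^{\eps}.
\end{equation}
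For either sign of $r$, the periodic distribution
\begin{equation*}
g(u):=a_0+\sum_{n\neq0}\lambda(n)|n|^{-ir}e(nu),
\end{equation*}
with $a_0=0$ for a cusp form and $a_0=\zeta(2ir)$ for an Eisenstein series, satisfies
\begin{equation}\label{automorphy}
g(\gamma u)=|cu+d|^{1-2ir}g(u)\quad\text{on } cu+d\neq0,\qquad\gamma=\big(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\big)\in\SL_2(\Z).
\end{equation}
For cusp forms, see \cite{MS}. For Eisenstein series, replace $ir$ by $\nu$ with $\Re\nu>1/2$. Then $g=\sum_{k\geq1}\sum_{l\in\Z}k^{-1-2\nu}\delta_{l/k}$, for which \eqref{automorphy} is a change of variables, and the general case follows by analytic continuation.

Fix a smooth function $V$ supported in $[1,2]$, and put
\begin{equation*}
S(\theta):=\sum_{n}\lambda(n)n^{-it}V(n/N)e(n\theta).
\end{equation*}

\begin{prop}\label{additive}
Let $T:=|t-r|$ be large, and suppose that
\begin{equation*}
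T^{1-4\delta}\leq|t+r|\leq T,\qquad Q\geq T^{1-2\delta},\qquad Q^2\leq N\leq T^{2+\delta}.
\end{equation*}
Then $\sum_\theta|S(\theta)|^2\ll T^{\eps}Q^2N$, where $\theta$ runs over the rationals in $[0,1)$ with denominator at most $Q$.
\end{prop}

In \S\ref{sec32} and \S\ref{sec33}, $T$ has this meaning. Note that $|t|,|r|\leq T$. Put
\begin{equation*}
C:=(N/T)^{1/2},\qquad H:=T^{5\delta}\geq N/Q^2 .
\end{equation*}
Call $\theta$ \emph{major} if $|\theta-a/c|\leq1/(cC)$ for some reduced fraction $a/c$ with $1\leq c\leq C/H$, and \emph{minor} otherwise.

\subsection{Major arcs}\label{sec32}
Here the ordinary large sieve suffices, because the arcs have small total measure. Let $\mathcal{D}(s,a/c)=\sum_{n\geq1}\lambda(n)e(an/c)n^{-s}$. Sorting by $d=(n,c)$ and using the Hecke relations, we get
\begin{equation}\label{chars}
\mathcal{D}\Big(s,\frac ac\Big)=\sum_{d\mid c}\frac{d^{-s}}{\varphi(c/d)}\sum_{\chi\bmod c/d}\tau(\bar\chi)\chi(a)\Big(\sum_{k\mid d}\frac{\mu(k)\chi(k)\lambda(d/k)}{k^{s}}\Big)\sum_{n\geq1}\frac{\lambda(n)\chi(n)}{n^s},
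\end{equation}
where $\tau(\bar\chi)$ is a Gauss sum. On $\Re s=1/2$, the last series is a primitive twist of $L(s,f)$ times a factor $O(c^\eps)$.

Let $Z\geq T$. Up to height $Z$, these twists have approximate functional equations of length at most $(cZ/d)^{1+\eps}$. By \eqref{RS} and the hybrid mean value theorem \cite[Theorem 6.4]{Mon}, their second moment over $\chi \bmod c/d$ and $|\Im s|\leq Z$ is $\ll(cZ)^{1+\eps}/d$. Orthogonality in $a$ now gives
\begin{equation}\label{meanD}
\sum_{\substack{a\bmod c\\(a,c)=1}}\int_{-Z}^{Z}|\mathcal{D}(\tfrac12+i\nu,a/c)|^2\,d\nu\ll(cZ)^{1+\eps}.
\end{equation}

Let $\theta=a/c+\beta$ be major, and take $Z=100N/(cC)$. By Mellin inversion,
\begin{equation*}
S(\theta)=\frac1{2\pi i}\int_{(2)}\mathcal{D}(s,a/c)W_\beta(s)\,ds,\qquad W_\beta(s)=\int\xi^{s-1-it}V(\xi/N)e(\beta\xi)\,d\xi .
\end{equation*}
Move the contour to $\Re s=1/2$. Integration by parts shows that the range $|\Im s|>Z$ is negligible. The remaining range equals
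\begin{equation*}
\int G(\xi)\xi^{-it}V(\xi/N)e(\beta\xi)\,d\xi,\qquad G(\xi)=\frac1{2\pi}\int_{-Z}^Z\mathcal{D}(\tfrac12+i\nu,a/c)\,\xi^{-1/2+i\nu}\,d\nu .
\end{equation*}
For fixed $a/c$ the points $\beta$ are $N^{-1}$-spaced, since $Q^2\leq N$. By the large sieve for integrals, the sum over $\beta$ of the squared modulus is $\ll N\int_0^\infty|G|^2$. By Plancherel and \eqref{meanD}, the total over all $a/c$ is
\begin{equation*}
\ll T^\eps N\sum_{c\leq C/H}\frac NC\leq T^\eps\frac{N^2}{H}\leq T^\eps Q^2N .
\end{equation*}

In the Eisenstein case we have also crossed poles at $1\pm ir$. Write the residues as an integral over the boundary of the union of the discs of radius $1/\log T$ about these points. Only the principal characters in \eqref{chars} contribute, and their terms are $O(T^\eps/c)$ on this boundary. Near $1\pm ir$, the second derivative test gives $W_\beta(s)\ll N|t\mp r|^{-1/2}$, and $W_\beta(s)$ is negligible unless $\beta\ll|t\mp r|/N$. This leaves $O(Q^2|t\mp r|/N)$ points $\theta$ for each $a/c$. So the residues contribute
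\begin{equation*}
\ll T^\eps\sum_{c\leq C}c\cdot c^{-2}Q^2N\ll T^\eps Q^2N .
\end{equation*}

\subsection{Minor arcs}\label{sec33}
We cover the minor points by overlapping Farey arcs and transform on each arc, in the spirit of Jutila \cite{Ju}. Put
\begin{equation*}
s_1=-(t+r),\quad s_2=t-r,\quad D=H^{-4},\quad C_1=CH^2,\quad C_2=2QH^2/C .
\end{equation*}
The numbers $Q_1=DC_1^2=N/T$ and $Q_2=DC_2^2=4Q^2T/N$ satisfy $Q_1Q_2=4Q^2$. These parameters meet the conditions of Theorem \ref{thm1}.

\begin{lemma}\label{cover}
For each minor $\theta$ there are $\gg H^4$ reduced fractions $a/c$ with
\begin{equation}\label{arc}
C_1/2\leq c\leq C_1,\qquad 1\leq C^2(\theta-a/c)\leq2 .
\end{equation}
\end{lemma}

\begin{proof}
We count the primitive points of the unimodular lattice $\{(c/C,\,C(c\theta-a))\}$ in a trapezoid of area $3H^4/8$ lying within $O(H^2)$ of the origin. As $\theta$ is minor, all non-zero vectors have length at least $1/H$. So the number of points in the trapezoid that are divisible by $k$ is $3H^4/(8k^2)+O(H^3/k)$ for $k\ll H^3$, and is zero for larger $k$. M\"obius inversion gives the claim.
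\end{proof}

Complete each fraction \eqref{arc} to $\gamma=\big(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\big)\in\SL_2(\Z)$ with $x:=-d/c\in[0,1)$, and put $y:=\gamma^{-1}\theta$. From $\gamma u-a/c=c^{-2}(x-u)^{-1}$ we get
\begin{equation}\label{geometry}
x-y=\frac1{c^2(\theta-a/c)}\in[D/2,4D],\qquad \gamma u-\theta=\Big(\theta-\frac ac\Big)\frac{u-y}{x-u}.
\end{equation}
The denominator of $x$ is at most $C_1$. If $\theta$ has denominator $q$, then $y$ has denominator $cq(\theta-a/c)\leq C_2$. Moreover $x$ determines $\gamma$ up to an integer translation on the left, so $(x,y)$ determines $\theta\in[0,1)$ and $\gamma$. Thus the pairs $(\theta,\gamma)$ inject into a product of two Farey sets.

Next we express $S(\theta)$ through the transform $\T$. Fourier inversion gives
\begin{equation*}
S(\theta)=\int g(u)\,k(u-\theta)\,du,\qquad k(\omega)=\int\xi^{-is_2}V(\xi/N)e(-\xi\omega)\,d\xi .
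\end{equation*}
There is a stationary point only if $1/(4\pi)\leq C^2|\omega|\leq1/(2\pi)$. After the substitution $\xi\mapsto\xi/|\omega|$, the size of $\omega$ enters the integral only through the amplitude. The second derivative test and integration by parts therefore give
\begin{equation*}
k(\omega)=NT^{-1/2}|\omega|^{is_2}V_1(C^2\omega)+k_0(\omega).
\end{equation*}
Here $V_1$ has bounded derivatives and is supported in $1/20\leq|\omega|\leq1/2$. The function $k_0$ and its derivatives are negligible in $L^1$, so its pairing with $g$ is negligible.

Replace $u$ by $\gamma u$, and use \eqref{automorphy}, \eqref{geometry} and $s_1=-2r-s_2$. Up to a negligible error,
\begin{equation}\label{folded}
|S(\theta)|=\frac{N}{c\sqrt T}\,\bigg|\int g(u)\,|u-x|^{is_1}|u-y|^{is_2}\,V_1\Big(C^2\Big(\theta-\frac ac\Big)\frac{u-y}{x-u}\Big)\frac{du}{|u-x|}\bigg| .
\end{equation}
On the support of the integrand,
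\begin{equation}\label{support}
\frac1{40}\leq\Big|\frac{u-y}{x-u}\Big|\leq\frac12,\qquad \frac D3\leq x-u\leq8D,\qquad |u-y|\geq\frac D{120}.
\end{equation}
Since $|s_1|\leq|s_2|$, the derivative of $s_1\log|u-x|+s_2\log|u-y|$ has size $\asymp T/D$ there. By integration by parts, we may therefore replace $g$ in \eqref{folded} by
\begin{equation*}
g_M(u):=\sum_{0<|n|\leq M}\lambda(n)|n|^{-ir}e(nu),\qquad M:=T^{1+\eps}/D .
\end{equation*}

Let $z$ be the largest multiple of $D/1000$ not exceeding $x$, and write $x=z+D\tilde x$, $y=z+D\tilde y$, $u=z+D\tilde u$. Cut $[-10,10]$ into intervals of length $1/1000$. Then $\tilde x$ lies in $I=[0,1/1000]$, and $\tilde y$ lies in one of these intervals, say $J$. By \eqref{geometry} and \eqref{support}, $J$ is disjoint from $I$, and the integrand is supported on intervals $K$ disjoint from both.

As a function of $\tilde u$, the amplitude in \eqref{folded} has bounded derivatives. Expanding it in a Fourier series on $[-10,10]$, we find, up to a negligible error,
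\begin{equation*}
|S(\theta)|^2\ll\frac N{H^4}\sum_K\sum_{l\in\Z}\frac1{1+l^2}\Big|\int_Kg_M(z+D\tilde u)\,e\Big(\frac{l\tilde u}{20}\Big)|\tilde u-\tilde x|^{is_1}|\tilde u-\tilde y|^{is_2}\,d\tilde u\Big|^2 .
\end{equation*}
Sum this over all pairs $(\theta,\gamma)$, and apply Theorem \ref{thm1} for each $z$, $J$, $K$ and $l$. Only finitely many triples $(I,J,K)$ occur. With Lemma \ref{cover} and \eqref{RS}, we obtain
\begin{equation*}
H^4\sum_{\theta\text{ minor}}|S(\theta)|^2\ll 1+\frac N{H^4}\cdot\frac{Q^2}T\cdot\frac1D\int_0^1|g_M(u)|^2\,du\ll T^\eps H^4Q^2N .
\end{equation*}
This completes the proof of Proposition \ref{additive}.\qed

\subsection{Proof of Theorem \ref{thm2}}\label{sec34}
Write $T_0=1+|t|+|r|$ and $T_1=1+\big||t|-|r|\big|$. By enlarging $Q$, we may assume $Q\geq T_0^{1-\delta}$. The term $q=1$ is covered by the convexity bound.

For $q>1$, use the approximate functional equation \cite[Theorem 5.3, Proposition 5.4]{IK}, a dyadic partition of unity, and the Mellin integral that defines the weight. Then pass from primitive characters to additive ones by Gauss sums. It remains to prove
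\begin{equation}\label{goal}
\sum_\theta|S(\theta)|^2\ll(QT_0)^{O(\eps)}Q^2N\qquad\text{for } N\leq(QT_0)^\eps Q(T_0T_1)^{1/2},
\end{equation}
where $t$ is replaced by any $t'$ with $|t'-t|\leq(QT_0)^\eps$.

If $N\leq(QT_0)^\eps Q^2$, or if $T_0$ is bounded, \eqref{goal} follows from the large sieve and \eqref{RS}. Otherwise $Q^2<T_0T_1$, and so
\begin{equation*}
Q<T_0,\qquad T_1>T_0^{1-2\delta},\qquad Q^2\leq N\leq T_0^{2+2\eps}.
\end{equation*}
Choose the sign of $r$ so that $t'r\leq0$. Then $|t'-r|\asymp T_0$ and $|t'-r|\geq|t'+r|\asymp T_1$. For small $\eps$ and large $T_0$, Proposition \ref{additive} applies and gives \eqref{goal}.\qed

\section{An application: proof of Theorem \ref{thm3}}

We use the zero detection method of \cite[Chapter 12]{Mon}. We may assume that $Q$ is large and that $\chi$ is non-trivial. Write $L(s,f)^{-1}=\sum\mu_f(n)n^{-s}$, and put
\begin{equation*}
M(s,\chi)=\sum_{n\leq Q^2}\frac{\mu_f(n)\chi(n)}{n^{s}},\qquad L(s,f\otimes\chi)M(s,\chi)=1+\sum_{n>Q^2}\frac{b_n\chi(n)}{n^s}.
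\end{equation*}
The coefficient $\mu_f(n)$ vanishes unless $n=kl^2$ with $kl$ squarefree, and then $|\mu_f(n)|=|\lambda(k)|$. So $\mu_f(n)$ and $b_n$ also satisfy \eqref{RS}.

Let $Y=Q^{4/(3-2\sigma)}$, and let $\rho$ be a zero as in the theorem. The zero cancels the pole of $\Gamma(s-\rho)$ at $s=\rho$, so
\begin{equation*}
e^{-1/Y}+\sum_{n>Q^2}\frac{b_n\chi(n)}{n^{\rho}}e^{-n/Y}=\frac1{2\pi i}\int_{(1/2)}L(s,f\otimes\chi)M(s,\chi)\,Y^{s-\rho}\,\Gamma(s-\rho)\,ds .
\end{equation*}
Hence at least one of the inequalities
\begin{gather}
\Big|\sum_{Q^2<n\leq Y\log^2Q}b_n\chi(n)n^{-\rho}e^{-n/Y}\Big|\gg1,\label{class1}\\
\int_{|\nu-t|\leq\log^2Q}|L(\tfrac12+i\nu,f\otimes\chi)M(\tfrac12+i\nu,\chi)|\,d\nu\gg_\sigma Y^{\sigma-1/2}\label{class2}
\end{gather}
holds.

In \eqref{class1}, split the sum into dyadic ranges $n\asymp X$. Remove the factor $n^{\sigma+it-\rho}$, which has bounded variation on each range, by partial summation. By the large sieve, the number of characters satisfying \eqref{class1} is
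\begin{equation*}
\ll Q^\eps\max_{Q^2\leq X\leq Y\log^2Q}(Q^2+X)X^{1-2\sigma}\ll Q^\eps Y^{2-2\sigma}.
\end{equation*}
For \eqref{class2}, use Cauchy--Schwarz, Theorem \ref{thm2} for the $L$-function, and the large sieve for $M(s,\chi)$. The number of characters satisfying \eqref{class2} is then $\ll Q^{2+\eps}Y^{1/2-\sigma}$. With our choice of $Y$, both bounds equal $Q^{8(1-\sigma)/(3-2\sigma)+\eps}$.\qed

\end{document}
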